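\documentclass[12pt]{amsart}
\usepackage{amssymb}
\swapnumbers
\def\ord{{\rm ord}}
\def\ac{{\rm ac}}
\def\Re{{\rm Re}\,}
\def\AA{{\mathbf A}}
\def\CC{{\mathbf C}}
\def\FF{{\mathbf F}}
\def\GG{{\mathbf G}}
\def\LL{{\mathbf L}}
\def\NN{{\mathbf N}}
\def\QQ{{\mathbf Q}}
\def\RR{{\mathbf R}}
\def\ZZ{{\mathbf Z}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cH{{\mathcal H}}
\def\cK{{\mathcal K}}
\def\cO{{\mathcal O}}
\def\cW{{\mathcal W}}
\def\gb{{\mathfrak b}}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{prop}[subsection]{Proposition}
\numberwithin{equation}{subsection}

\begin{document}

\title[The Denef--Sperber bound with lower order terms]{The Denef--Sperber bound with arbitrary lower order terms, and Hua's inequality in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
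The bound $c\,p^{-\sigma m}m^{\kappa-1}$ for the exponential sums modulo $p^m$ of a nondegenerate form, conjectured by Denef and Sperber and proved by Cluckers, is shown to hold with the same $\sigma$ and the same $\kappa$, uniformly, after adding arbitrary terms of lower degree. For moduli without small prime factors we also obtain the conjecture of Cluckers and Nguyen, with $\varepsilon=0$ and with constant $1$.
\end{abstract}

\maketitle

\section{Introduction}

For $g\in\ZZ[x_1,\ldots,x_n]$ and an integer $N>0$, put
$$
S_g(N):=\frac1{N^n}\sum_{x\in(\ZZ/N\ZZ)^n}\exp\Big(2\pi i\frac{g(x)}N\Big).
$$
If $f$ is homogeneous and nondegenerate, Cluckers \cite{C} proved that
$|S_f(p^m)|\leq c\,p^{-\sigma m}m^{\kappa-1}$ for all large primes $p$ and all $m>0$, with $\sigma$ and $\kappa$ read off from the Newton polyhedron.

In one variable much more is true: Hua's bound \cite{Hua} only involves the leading term. We prove the same in $n$ variables. The terms of lower degree are unrestricted, and may depend on $p$ and $m$. Nothing is lost, either in the exponent of $p$ or in the power of $m$.

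Such terms destroy nondegeneracy, and with it the explicit formula on which \cite{C} rests. We bound instead the Betti numbers behind the sums. The central point is that the cohomology in the critical degree can only grow when the lower order terms are made to tend to zero.

\subsection*{Notation}
Throughout, $f$ is a nonzero form of degree $d\geq2$ over $\ZZ$ in $n$ variables. A polynomial $g$ has \emph{leading form} $f$ if $\deg(g-f)<d$.

Let $\Delta_0(f)$ be the convex hull of ${\rm Supp}(f)+\RR_+^n$. One calls $f$ \emph{nondegenerate} if, for every face $\tau$ of $\Delta_0(f)$, including $\Delta_0(f)$ itself, the part of $f$ supported on $\tau$ has no critical point in $(\CC^\times)^n$. Let $(1/\sigma(f),\ldots,1/\sigma(f))$ be the point where the diagonal enters $\Delta_0(f)$, and let $\kappa(f)$ be the codimension of the smallest face through this point.

Let $\sigma>0$ be rational and let $1\leq\kappa\leq n$. A \emph{resolution of type $(\sigma,\kappa)$} of $f$ is a projective birational map $\pi:Y\to\AA^n_\CC$ with $Y$ smooth, together with a simple normal crossings divisor $E_*+\sum_iE_i$, such that:
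\begin{itemize}
\item $E_*$ is smooth (possibly empty or disconnected), the $E_i$ are irreducible and cover the exceptional locus, and ${\rm div}(f\circ\pi)=E_*+\sum N_iE_i$;
\item if $\nu_i-1$ is the order of the Jacobian of $\pi$ along $E_i$, then $\nu_i\geq\sigma N_i$ for all $i$, and each point lies on at most $\kappa$ of the $E_i$ with $\nu_i=\sigma N_i$.
\end{itemize}

\section{The main results}

\begin{theorem}\label{A}
Let $f$ be nondegenerate, $\sigma=\sigma(f)$ and $\kappa=\kappa(f)$. There are $c>0$, depending only on $\Delta_0(f)$, and $M>0$, depending only on $f$, such that
\begin{equation}\label{main}
|S_g(p^m)|\leq c\,p^{-\sigma m}\,m^{\kappa-1}
\end{equation}
for all primes $p>M$, all $m>0$, and all $g\in\ZZ[x]$ with leading form $f$.
\end{theorem}

Nondegeneracy only serves to provide a resolution.

\begin{theorem}\label{B}
Let $f$ be any form having a resolution of type $(\sigma,\kappa)$. Then (\ref{main}) holds for all $p>M$, all $m>0$ and all $g\in\ZZ[x]$ with leading form $f$, where $c$ depends only on $n,d,\sigma$, and $M$ only on $f$.
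\end{theorem}

\begin{theorem}\label{Hu}
Let $f$ be any form, and let $s$ be the dimension of its critical locus in $\CC^n$. There is $M>0$, depending only on $f$, such that
$$
|S_g(N)|\leq N^{-(n-s)/d}
$$
for all $g\in\ZZ[x]$ with leading form $f$ and all $N$ without prime factors $\leq M$.
\end{theorem}

Equality holds in Theorem \ref{Hu} when $s=0$, $g=f$ and $N=p^d$.

The case $g=f$ of Theorem \ref{A} is the main theorem of \cite{C}, which completed the work of Denef and Sperber \cite{DS}. Its extensions in \cite{C2}, \cite{CaN} require the whole phase to be nondegenerate. The case $g=f$ of Theorem \ref{B} is Igusa's conjecture \cite{I} at large primes, with a refined power of $m$. That conjecture is proved for non-rational singularities in \cite{CMN}, and up to a factor $p^{\sigma-1/2}$ for rational singularities in \cite{N2}; see also \cite{NY}.

Cluckers and Nguyen \cite{CN} conjecture that $|S_g(N)|\ll_{g,\varepsilon}N^{-(n-s)/d+\varepsilon}$, and Nguyen \cite{N1} proves this with $2(d-1)$ in place of $d$. It is further asked in \cite{CN} whether one can take $\varepsilon=0$, and whether the constant can depend on the leading form only. Theorem \ref{Hu} answers both questions away from finitely many primes. We prove nothing at the primes $p\leq M$, and our $M$ is not explicit.

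\section{The cohomology of contact loci}\label{s3}

In sections \ref{s3} to \ref{s6} varieties are complex. Cohomology has coefficients in $\FF_\ell$, for a fixed odd prime $\ell\equiv1\bmod d$. For $A$ locally closed in $V$, put $H^*_A(V)=H^*(U,U\setminus A)$, with $U$ any open set in which $A$ is closed. If $V$ is a smooth variety and $A$ is semialgebraic, then $H^j_A(V)$ is dual to $H_c^{2\dim V-j}(A)$. We often use that a space fibred in closed half-spaces has $H^*_c=0$.

Let $B$ be a smooth affine variety with an \'etale map $a=(a_j):B\to\AA^r$. Let $G$ be a nonzero regular function on $X=\AA^n\times B$. For $e\in\NN^r$, let $V_e$ be the smooth variety of triples $v=(x,u,P)$, where $x\in\CC[t]^n$ and $u\in\CC[t]^r$ have degree $<L$, all $u_j(0)$ are nonzero, and $P\in B$ satisfies $a_j(P)=(t^{e_j}u_j)(0)$. Inverting $a$ near $P$, one gets from $v$ a germ of a holomorphic arc $\gamma$ in $X$, along which $a_j=t^{e_j}u_j$. The integer $L$ is taken as large as needed; increasing it does not affect the groups and maps below.

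For $m\geq0$ let $F_m(v)$ be the coefficient of $t^{m-1}$ in $G\circ\gamma$, and put
$$
A_{e,m}:=\{v\in V_e\mid \ord_t(G\circ\gamma)\geq m-1,\ \Re F_m(v)\leq0\},\qquad
H^*(e,m):=H^*_{A_{e,m}}(V_e).
$$
Call $G$ \emph{homogeneous} if $B$ has a factor $\AA^1$, whose coordinate $a_0$ is one of the $a_j$, the other $a_j$ come from the other factor, and $G$ is a form of degree $d$ in $(x,a_0)$.

\begin{lem}\label{comp}
If $G$ is homogeneous, or if $B$ is a point and $G=f$, then $H^*(e,m)\to H^*_{\{\Re F_m\leq0\}}(V_e)$ is an isomorphism.
\end{lem}
\begin{proof}
Consider the locus where $G\circ\gamma$ has order $j<m-1$, with leading coefficient $h$. Let $c\in\CC$ act on it by multiplying $(x,u_0)$, resp.\ $x$, by $\exp(ct^{m-1-j})$ modulo $t^L$. This fixes $h$ and adds $dhc$ to $F_m$. So the part of this locus where $\Re F_m\leq0$ is fibred in closed half-planes.
\end{proof}

\subsection{}\label{res}
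Let $\pi:Y\to X$ be the blow-up of an ideal $\gb$. Suppose that $Y$ is smooth and that
$$
\gb\cO_Y=\cO_Y\big(-\textstyle\sum b_iE_i\big),\quad
{\rm div}(G\circ\pi)=E_*+\sum N_iE_i,\quad
{\rm div}(a_j\circ\pi)=\sum_i e_{ij}E_i,
$$
where all $b_i>0$, the divisor $E_*$ is smooth, and $E_*+\sum E_i$ has simple normal crossings. Put $e_i=(e_{ij})_j$ and
$$
\nu_i:=1+\ord_{E_i}({\rm Jac}\,\pi)-\textstyle\sum_je_{ij}\geq0.
$$
Let $k=(k_i)$ be a vector of natural numbers whose support $I$ satisfies $\bigcap_{i\in I}E_i\neq\emptyset$. Put $N(k)=\sum k_iN_i$, and define $\nu(k)$, $b(k)$, $e(k)$ likewise. Let $W_k\subset V_{e(k)}$ be the set of arcs whose lift $\tilde\gamma$ to $Y$ has order $k_i$ along each $E_i$. Let $T_I$ be the product of the punctured normal bundles of the $E_i$, $i\in I$, over $\bigcap_{i\in I}E_i\setminus\bigcup_{i\notin I}E_i$. Leading coefficients define a map $\ac:W_k\to T_I$. On $W_k$, the coefficient of $t^{N(k)}$ in $G\circ\gamma$ comes from a function on $T_I$ which does not depend on $k$. Let $T_I^-$ be the set where this function has real part $\leq0$.

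We also need arcs with two contact points. Given $e,e'$, a point $v\in V_{e+e'}$ and a small $\epsilon\in\CC$, let $\gamma_{v,\epsilon}$ be the arc with the same $x$ and with $a_j=t^{e_j}(t+\epsilon)^{e'_j}u_j$.

\begin{lem}\label{two}
Let $v_0\in W_{k''}$, with $e(k'')=e+e'$. There is a closed disc $\Delta$ around $0$ such that the following holds for $(v,\epsilon)$ near $(v_0,0)$ and $\gamma=\gamma_{v,\epsilon}$.

{\rm(i)} The ideal $\gamma^*\gb$ has at most $b(k'')$ zeros in $\Delta$, counted with multiplicity. In case of equality, $\tilde\gamma$ is uniformly close to the lift of $v_0$ and meets each $E_i$ with total multiplicity $k''_i$.

{\rm(ii)} Let $k''=k+k'$, with $e(k)=e$ and $e(k')=e'$. The conditions $\tilde\gamma^*E_i=k_i[0]+k'_i[-\epsilon]$ on $\Delta$ define a submanifold $\cW$ of $V_{e+e'}\times\CC$ of codimension $\nu(k'')$, on which $\epsilon$ is a submersion.
\end{lem}
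\begin{proof}
Let $\gamma_0$ be the arc of $v_0$, and let $h\in\gb$ generate $\gb\cO_Y$ at $\tilde\gamma_0(0)$. Take $\Delta$ so small that $h\circ\gamma_0$ vanishes only at $0$, and that $\tilde\gamma_0(\Delta)$ lies in a chart on which $h$ generates $\gb\cO_Y$ and the $E_i$ are coordinate hyperplanes $z_i=0$. By Rouch\'e's theorem $h\circ\gamma$ has $b(k'')$ zeros in $\Delta$. If $\gamma^*\gb$ has as many, then $(h'/h)\circ\gamma$ is holomorphic for each generator $h'$ of $\gb$. It is close to $(h'/h)\circ\gamma_0$ on $\partial\Delta$, hence on $\Delta$. This proves (i).

Let $\cH$ be the Banach space of $(n+r)$-tuples of functions continuous on $\Delta$ and holomorphic inside. For $w\in\cH$ consider the arc $z_i=t^{k_i}(t+\epsilon)^{k'_i}w_i$ in $Y$, with exponents zero for the coordinates which define no $E_i$. Let $w_0$ correspond to $\tilde\gamma_0$. Applying $\pi$ gives a holomorphic map $(w,\epsilon)\mapsto(x,u,\epsilon)\in\cH\times\CC$ near $(w_0,0)$, since $u_j$ is a unit in $z$ times $\prod_i w_i^{e_{ij}}$. Its derivative in $w$ at $(w_0,0)$ is multiplication by a matrix whose determinant vanishes only at $t=0$, to the order $\nu=\nu(k'')$. So this derivative is injective, and its image has codimension $\nu$ and contains $t^\nu\cH$. The map is therefore locally an embedding of codimension $\nu$. For $L\geq\nu$, its fibre over $\epsilon=0$ is transversal to the polynomials of degree $<L$. By (i) and the maximum principle, $\cW$ is locally the intersection of the image with these polynomials.
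\end{proof}

Taking $k'=0$, one sees that $W_k$ is a submanifold of codimension $\nu(k)$, open and closed in $\{\ord\,\gb=b(k)\}$. Filter $A_{e,m}$ by the closed sets $A^\beta_{e,m}=A_{e,m}\cap\{\ord\,\gb\geq\beta\}$, whose codimension tends to infinity with $\beta$. As in \cite{BFLN}, this gives a spectral sequence converging to $H^*(e,m)$. Its first page is the sum of the groups
$$
H^*[k,m]:=H^*_{A_{e,m}\cap W_k}(V_e),\qquad e(k)=e.
$$

\begin{lem}\label{page}
Let $k$ have support $I$. If $N(k)<m-1$, then $H^*[k,m]=0$. Otherwise $\ac^*$ and the Thom isomorphism identify $H^{j+2\nu(k)}[k,m]$ with $H^j_{T_I^-}(T_I)$ if $N(k)=m-1$, and with $H^j(T_I)$ if $N(k)\geq m$.
\end{lem}
\begin{proof}
Let $Y_k$ be the space of jets on $Y$, of large order, with contact orders $k$. The map $Y_k\to T_I$ is a bundle of affine spaces. By \cite[Lemma 3.4]{DL}, the fibres of the map induced by $\pi$ on such jets are affine spaces, of dimension the order of the Jacobian. Hence $Y_k\to W_k$ is a surjective submersion with acyclic fibres. Both maps thus induce isomorphisms on cohomology over every open set, and we may compute on $Y_k$. This settles the case $N(k)\geq m-1$.

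If $j=m-1-N(k)>0$, then $A_{e,m}$ is given on $Y_k$ by two conditions: a local equation of $E_*$ has order $\geq j$, and its $j$-th coefficient, multiplied by a unit on $T_I$, has real part $\leq0$. This set is fibred in closed half-spaces.
\end{proof}

\begin{cor}\label{form}
Let $B$ be a point and $G=f$, with a resolution of type $(\sigma,\kappa)$. Write $H^*_f(m)$ for $H^*(e,m)$. Then $H^j_f(m)=0$ for $j<2\sigma(m-1)$, and $\dim H^j_f(m)=O(m^{\kappa-1})$ for $j\leq2\sigma(m+1)$.
\end{cor}
\begin{proof}
As $\pi$ is projective and $\AA^n$ is smooth, some $-\sum b_iE_i$ with all $b_i>0$ is relatively very ample, and we are in the situation of \ref{res}. Only the $k$ with $N(k)\geq m-1$ and $2\nu(k)\leq j$ contribute in degree $j$. Since $\nu(k)\geq\sigma N(k)$, the first claim follows. For $j\leq2\sigma(m+1)$, both $\nu(k)-\sigma N(k)$ and $|\nu(k)-\sigma m|$ are bounded. So the $k_i$ with $\nu_i>\sigma N_i$ are bounded. At most $\kappa$ of the other $k_i$ are nonzero, and a positive linear form in them takes boundedly many values. This leaves $O(m^{\kappa-1})$ vectors $k$.
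\end{proof}

\section{Products and finite generation}\label{s4}

Until Theorem \ref{betti}, suppose that $G$ is homogeneous and that the divisor of $G$ is smooth and reduced where $\prod a_j\neq0$. By Hironaka's theorem we can choose $\pi$ as in \ref{res}, with $\bigcup E_i$ the preimage of $\{\prod a_j=0\}$. Each $V_e$ is then a finite union of strata $W_k$.

Let $V$ be a manifold, $\Omega$ an open neighbourhood of $V\times\{0\}$ in $V\times[0,\infty)$, and $\Omega'$ the part of $\Omega$ where the last coordinate $\epsilon$ is positive. Every open $U\subset\Omega$ is a manifold with boundary, so $U\cap\Omega'\to U$ is a homotopy equivalence. Hence, for $A\subset\Omega$ locally closed, a class on $\Omega'$ with support in $A\cap\Omega'$ extends uniquely to a class with support in $A$. Restricting it to $\epsilon=0$ defines the \emph{specialization}
$$
{\rm sp}:H^*_{A\cap\Omega'}(\Omega')\to H^*_{A\cap\{\epsilon=0\}}(V).
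$$
It commutes with shrinking $\Omega$, with enlarging supports and with long exact sequences. It also exists in equivariant cohomology.

For $V=V_{e+e'}$ and $\Omega$ small, the jets of $\gamma_{v,\epsilon}$ at $t=0$ and at $t=-\epsilon$ define a map
$$
(\mu_1,\mu_2):\Omega'\to V_e\times V_{e'}.
$$
It is a submersion for each $\epsilon>0$, provided that $L$ is at least twice as large on the source as on the target.

Let $\alpha=(k',m')$ with $0\leq m'\leq N(k')$, and put $e'=e(k')$. Let $Z$ be the closure of $W_{k'}$ in $V_{e'}$, and $[Z]\in H_Z^{2\nu(k')}(V_{e'})$ its class. If $\mu_1\in A_{e,m}$ and $\mu_2\in Z$, then $G\circ\gamma_{v,\epsilon}=t^{m-1}(t+\epsilon)^{m'}h(t)$ with $h$ holomorphic and $\Re h(0)\leq0$. The limits of such points at $\epsilon=0$ lie in $A_{e+e',m+m'}$. So for $m\geq1$ we can define
$$
Z_\alpha:H^j(e,m)\to H^{j+2\nu(k')}(e+e',m+m'),\qquad
\xi\mapsto{\rm sp}(\mu_1^*\xi\cup\mu_2^*[Z]).
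$$
The \emph{type} of a pair $(k,m)$ with $1\leq m\leq N(k)+1$ consists of the support of $k$ and of the information whether $m\leq N(k)$.

\begin{lem}\label{op}
{\rm(i)} On $H^*(e,m)$, the maps $Z_\alpha$ with given $e'$, $m'$ and $\nu(k')=\nu'$ span a space of dimension at most $\dim H^{2\nu'}(e',m')$.

{\rm(ii)} The map $Z_\alpha$ comes from a map of spectral sequences. On the first page it sends $H^*[k,m]$ into $H^*[k+k',m+m']$, and to zero if there is no such stratum. If the two pairs have the same type, it is the identity under the identifications of Lemma \ref{page}.
\end{lem}
\begin{proof}
Define $A'$ as $A_{e',m'}$, but with $(-1)^mG$ instead of $G$. It contains $Z$. Scaling $(x,u_0)$ by a root of unity shows that $H^*_{A'}(V_{e'})\cong H^*(e',m')$. Let $\cF$ be the sum of the residues at $0$ and $-\epsilon$ of $(G\circ\gamma_{v,\epsilon})\,t^{-m}(t+\epsilon)^{-m'}dt$. As a contour integral, $\cF$ extends continuously to $\epsilon=0$, where it equals $F_{m+m'}$. One has $\Re\cF\leq0$ on $\mu_1^{-1}A_{e,m}\cap\mu_2^{-1}A'$. By Lemma \ref{comp}, the formula ${\rm sp}(\mu_1^*\xi\cup\mu_2^*\eta)$ therefore defines a bilinear map
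$$
H^*(e,m)\times H^*_{A'}(V_{e'})\to H^*(e+e',m+m').
$$
Its value at $\eta=[Z]$ is $Z_\alpha$. This proves (i).

The sets $\mu_1^{-1}A^\beta_{e,m}\cap\mu_2^{-1}Z$, completed at $\epsilon=0$ by $A^{\beta+b(k')}_{e+e',m+m'}$, are closed in $\Omega$. This gives the map of spectral sequences. Let $b(k'')=b(k)+b(k')$. By excision, the component $H^*[k,m]\to H^*[k'',m+m']$ can be computed near $W_{k''}\times\{0\}$. There, by Lemma \ref{two}(i), the set $\mu_1^{-1}\overline{W_k}\cap\mu_2^{-1}Z$ is empty unless $k''=k+k'$. If $k''=k+k'$, it equals $\mu_1^{-1}W_k\cap\mu_2^{-1}W_{k'}=\cW\cap\Omega'$.

Suppose now that the types agree. Since $(\mu_1,\mu_2)$ is a submersion, the product of the two Thom classes pulls back to the Thom class of $\cW$. By Lemma \ref{two}(ii), this specializes to the Thom class of $W_{k''}$. In the coordinates of that lemma, $\ac\circ\mu_1$ is given on $\cW$ by $(\epsilon^{k'_i}w_i(0))_i$. Rescaling the fibres of $T_I$ by positive numbers preserves $T_I^-$, and deforms this map into $(w_i(0))_i$. The latter extends to $\epsilon=0$ as $\ac$.
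\end{proof}

Let $\delta_i$ be the unit vectors. Let $\Gamma_I$ be the monoid generated by the $(\delta_i,N_i)$ and the $(\delta_i,0)$ with $i\in I$.

\begin{prop}\label{fg}
There are finitely many pairs $(\xi,I)$, with each $\xi$ in some $H^j(e,m)$, having the following property. For each $\alpha\in\Gamma_I$ choose any decomposition $\alpha=\alpha_1+\cdots+\alpha_l$ in $\Gamma_I$. Then the classes $Z_{\alpha_1}\cdots Z_{\alpha_l}\xi$ span $\bigoplus_{e,\,m\geq1}H^*(e,m)$.
\end{prop}
\begin{proof}
Sum the spectral sequences over $e$ and $m$. Adding $\alpha$ to $(k,m)$ decreases neither the support of $k$ nor $N(k)-m$. So the finitely many types can be ordered in such a way that they define a filtration of the first page which is preserved by all $Z_\alpha$.

Consider the graded piece of a type with support $I$. By Lemma \ref{page} it is a sum of copies of one finite dimensional space, indexed by the pairs $(k,m)$ of this type. By Lemma \ref{op}(ii), each $\alpha\in\Gamma_I$ acts by translating the index, or by zero if the type changes. This is a module over the Noetherian ring $\FF_\ell[\Gamma_I]$. It is generated by the finitely many pairs with all $k_i\leq1$: if $k_i\geq2$, one can subtract $(\delta_i,N_i)$ when $m>N_i$, and $(\delta_i,0)$ otherwise, without changing the type.

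The limit page inherits the filtration. Its graded pieces are subquotients of these modules, hence finitely generated. Take for the $\xi$ lifts of homogeneous generators. The stated classes then span the associated graded space, and each $H^*(e,m)$ is finitely filtered.
\end{proof}

\section{Steenrod powers}\label{s5}

Let $\delta\in\NN^r$ be the unit vector of the coordinate $a_0$. Replacing $u_0$ by $(t+\epsilon)u_0$ defines a map $\mu:V_{e+\delta}\times(0,\infty)\to V_e$. The function $F_m\circ\mu$ extends to $\epsilon=0$ as $F_m$. Using Lemma \ref{comp}, we get
$$
\rho:={\rm sp}\circ\mu^*:H^j(e,m)\to H^j(e+\delta,m).
$$

\begin{prop}\label{smith}
Put $w=(\ell-1)/d$ and $e^*=\ell e+w\delta$. Let $m\geq1$, and let $\xi\in H^j(e,m)$ be nonzero.

{\rm(i)} One has $H^i(e^*,\ell m)\neq0$ for some $i\leq\ell j$.

{\rm(ii)} If $H^i(e^*,\ell m)=0$ for all $i<\ell j$, then $\rho\xi\neq0$.
\end{prop}
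\begin{proof}
Write $V=V_e$ and $V^+=\{\Re F_m>0\}$, so that $\xi\in H^j(V,V^+)$. Let $\Sigma$ be the group of $\ell$-th roots of unity. The external Steenrod power $P\xi\in H^{\ell j}_\Sigma((V,V^+)^\ell)$ is an equivariant lift of $\xi^{\times\ell}$. Its restriction to the diagonal lies in $H^*(B\Sigma)\otimes H^*(V,V^+)$ and is nonzero, because one of its components is a nonzero class tensored with $\xi$ \cite[Ch.~VII]{SE}.

Write $z$ for the variable on $V_{e^*}$, and use polynomials of degree $<\ell L$ there. For $\epsilon>0$ put $t=z^\ell-\epsilon$. This is a local coordinate at each of its zeros $z_1=\epsilon^{1/\ell},z_2,\ldots,z_\ell$. On a small $\Omega'\subset V_{e^*}\times(0,\infty)$, let $\Phi_i\in V$ be the expansion of $(z^{-w}x,u)$ in $t$ at $z_i$, with the point of $B$ chosen by continuity. Since $wd=\ell-1$, homogeneity gives
\begin{equation}\label{contour}
\cF:=\sum_iF_m\circ\Phi_i=\frac{\ell}{2\pi\sqrt{-1}}\oint G(x,a)\,\frac{dz}{(z^\ell-\epsilon)^m},
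\end{equation}
where $a_0=z^wt^{e_0}u_0$, and $a_j=t^{e_j}u_j$ for $j\neq0$. The contour is a small circle around $0$ enclosing the $z_i$. So $\cF$ extends to $\epsilon=0$ as $\ell F_{\ell m}$.

Let $\zeta\in\Sigma$ act by $(x,u)\mapsto(\zeta^{-w}x(\zeta z),u(\zeta z))$, and take $\Omega$ invariant. Then
$$
\Phi=(\Phi_i)_i:(\Omega',\{\Re\cF>0\})\to(V,V^+)^\ell
$$
is equivariant. Put $\eta={\rm sp}\,\Phi^*P\xi$. The fixed points are the $(z^wx'(z^\ell),u'(z^\ell))$, and they form a copy of $V$. On them $\Phi$ is the diagonal composed with the shift $t\mapsto t+\epsilon$, which extends to $\epsilon=0$ as the identity. Hence $\eta$ restricts on the fixed locus to the diagonal restriction of $P\xi$, and $\eta\neq0$. The spectral sequence of equivariant cohomology now gives (i). Under the hypothesis of (ii), it shows that the ordinary class $\eta_0={\rm sp}(\Phi_1^*\xi\cup\cdots\cup\Phi_\ell^*\xi)$ underlying $\eta$ is nonzero.

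We now move one zero of $a_0$ from $0$ to $z_1$. For $\tau\in[0,1]$, multiply $u_0$ by $1-\tau z_1/z$ in all the formulas. As $w\geq1$, the function $a_0$ stays holomorphic. So the integral (\ref{contour}) is continuous on $\Omega\times[0,1]$, and it is independent of $\tau$ at $\epsilon=0$. The $\Phi_i$ with $i\neq1$ are defined for all $\tau$. Near $z_1$, the factor $1-\tau z_1/z$ is $t+\epsilon(1-\tau^\ell)$ times a unit which is continuous up to $\tau=1$. Thus $\Phi_1=\mu\circ\Psi$ for $\tau<1$, where
$$
\Psi:\Omega'\times[0,1]\to V_{e+\delta}\times[0,\infty)
$$
is continuous, with last component $\epsilon(1-\tau^\ell)$.

Let $\tilde\xi$ be the extension of $\mu^*\xi$ to $V_{e+\delta}\times[0,\infty)$. The class $\Psi^*\tilde\xi\cup\Phi_2^*\xi\cup\cdots\cup\Phi_\ell^*\xi$ has support in $\{\Re\cF\leq0\}$. By homotopy invariance, its specializations at $\tau=0$ and at $\tau=1$ agree. The first is $\eta_0$. At $\tau=1$ the first factor is a pull-back of $\rho\xi$. So $\rho\xi\neq0$.
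\end{proof}

\section{Upper bounds for Betti numbers}\label{s6}

Cohomology in a non-integral degree is understood to be zero.

\begin{theorem}\label{betti}
Let $G$ be as in section \ref{s4}. Suppose that there are $\sigma>0$, $\kappa\geq1$ and $C$ such that, whenever $e_0\geq m\geq1$,
$$
H^j(e,m)=0\ \mbox{ for }j<2\sigma m-C,\qquad \dim H^{2\sigma m}(e,m)\leq Cm^{\kappa-1}.
$$
Then there is $C'$ such that, for all $e$ and all $m\geq1$:

{\rm(i)} $H^j(e,m)=0$ for $j<2\sigma m$;

{\rm(ii)} $\rho$ is injective on $H^{2\sigma m}(e,m)$;

{\rm(iii)} $\dim H^j(e,m)\leq C'(1+j-2\sigma m)^{C'}m^{\kappa-1}$ for $j\geq2\sigma m$.
\end{theorem}
\begin{proof}
Let $\theta$ be the minimum of $\sigma$ and of the ratios $\nu_i/N_i$ for which $N_i>0$ and $H^{2\nu_i}(e_i,N_i)\neq0$. In Proposition \ref{fg}, decompose each $\alpha$ into generators. By Lemma \ref{op}(i), a generator $(\delta_i,m')$ acts as zero unless $\nu_i\geq\theta m'$. So $H^j(e,m)=0$ for $j<2\theta m-C''$, with $C''$ constant. Iterating Proposition \ref{smith}(i) removes $C''$. Proposition \ref{smith}(ii) then shows that $\rho$ is injective on every $H^{2\theta m}(e,m)$.

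Suppose that $\theta<\sigma$. Then $H^{2\theta m}(e,m)\neq0$ for some $(e,m)=(e_i,N_i)$. By Proposition \ref{smith}(i) this also happens with $m$ arbitrarily large. Applying $\rho^m$, it happens with $e_0\geq m$, against the hypothesis. So $\theta=\sigma$, which proves (i) and (ii). It follows from (ii) that $\dim H^{2\sigma m}(e,m)\leq Cm^{\kappa-1}$ for all $e$ and all $m\geq1$. Also $\dim H^0(e,0)$ is bounded.

Call $\nu_i-\sigma m'$ the excess of the generator $(\delta_i,m')$. Generators of negative excess act as zero. So, by Proposition \ref{fg}, the space $H^j(e,m)$ is spanned by classes $Z_{\alpha_0}Z_{\alpha_+}\xi$, where $\alpha_0$ is a sum of generators of excess zero and $\alpha_+$ is a sum of generators of positive excess. The sum $\alpha_+$ has $O(1+j-2\sigma m)$ terms. Hence the number of choices for $(\xi,\alpha_+)$ is polynomial in $1+j-2\sigma m$. Each choice determines the invariants $e'$, $m'\leq m$ and $\nu'=\sigma m'$ of $\alpha_0$. By Lemma \ref{op}(i), the corresponding classes span a space of dimension at most $\dim H^{2\sigma m'}(e',m')=O(m^{\kappa-1})$.
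\end{proof}

\subsection{}\label{double}
From now on $f$ has a resolution of type $(\sigma,\kappa)$. Let $B_1$ be a smooth affine variety with \'etale coordinates, and let $g\in\cO(B_1)[x]$ have leading form $f$. Put $B=\AA^1\times B_1\times\GG_m\times\AA^1$, with new coordinates $a_0$, $y$, $y'$. On $\AA^{2n}\times B$ consider
\begin{equation}\label{G}
G:=y\,a_0^d\big(g(x/a_0)-g(x'/a_0)\big)+y'a_0^d.
\end{equation}
This function is homogeneous. Because of $y'$, its divisor is smooth where $a_0\neq0$. Call $e$ \emph{adapted to $m$} if its entries for $a_0$, $y$, $y'$ are $0$, $0$, $m$.

\begin{cor}\label{dbl}
Theorem \ref{betti} applies to (\ref{G}), with $(2\sigma,2\kappa-1)$ in place of $(\sigma,\kappa)$.
\end{cor}
\begin{proof}
If $e_0\geq m$, then $G\equiv y(f(x)-f(x'))\bmod t^m$. Project $(V_e,\{\Re F_m>0\})$ to the space of the $(u,P)$. As $e$ varies, this base runs through finitely many homotopy types of finite complexes. Scaling $x$ and $x'$ by $y^{1/d}$ shows that the projection is locally trivial. By the join theorem for homogeneous polynomials \cite{O} and Lemma \ref{comp}, the fibre has cohomology $H_f^*(m)\otimes H^*_f(m)$. Now use Corollary \ref{form}.
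\end{proof}

For Theorem \ref{Hu} we need to know when the critical degree occurs. Let $\cO$ be a discrete valuation ring with uniformizer $\varpi$. Say that $g\in\cO[x]$ has a \emph{$d$-fold point} if $g(x_0+\varpi x)-g(x_0)\in\varpi^d\cO[x]$ for some $x_0\in\cO^n$. Call $f$ \emph{nonsingular} if $s=0$. Blowing up the origin then gives a resolution of type $(n/d,1)$.

\begin{lem}\label{strict}
Let $f$ be nonsingular, $d\geq3$ and $\sigma=n/d$. Let $B_1=\AA^1$, and suppose that $g\in\CC[t][x]$ has no $d$-fold point over $\CC[[t]]$. Let $e$ be adapted to $m$, with entry $1$ on $B_1$. Then $H^{4\sigma m}(e,m)=0$.
\end{lem}
\begin{proof}
By Theorem \ref{betti}(ii) we may increase $e_0$ at will. By the Leray spectral sequence for $H_c^*$, it suffices to fix $(u,P)$ and to show that the cohomology of the $(x,x')$-space with support in $\{\Re F_m\leq0\}$ vanishes in degrees $\leq4\sigma m$. On this space $F_m=\phi(x)-\phi(x')$ for some polynomial $\phi$.

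Suppose that $x=t^i(\xi_0+\xi_1t+\cdots)$ with $\xi_0\neq0$, $i<e_0$ and $l=m-1-di\geq1$. Then $\phi$ is $y(0)\nabla f(\xi_0)\cdot\xi_l$ plus a function of $\xi_0,\ldots,\xi_{l-1}$. Such a locus is fibred in closed half-spaces and may be discarded. The same holds for $x'$.

If $d\nmid m$, take $e_0=m$. What remains is the space where $x$ and $x'$ have order at least $\lceil(m-1)/d\rceil$. If $m\not\equiv1\bmod d$, its real codimension exceeds $4\sigma m$. If $m\equiv1$, then $F_m=y(0)(f(\xi_0)-f(\xi_0'))$ on it. This has an isolated singularity in $2n$ variables, so the cohomology lies in degree $4\sigma(m-1)+2n>4\sigma m$.

If $d\mid m$, take $e_0=m/d-1$. What remains is $x=t^{e_0}u_0\xi$, where $\phi$ is the coefficient of $t^{d-1}$ in a unit times $g(\xi)$. As before we discard the locus where $\xi(0)$ is not critical for $g\bmod t$. This leaves finitely many affine spaces of complex codimension $\sigma m$. On each of them $\phi$ is nonconstant, as there is no $d$-fold point. The same holds for $x'$. So the support is reduced to proper closed subsets of disjoint affine spaces of real codimension $4\sigma m$, and these carry no cohomology in degrees $\leq4\sigma m$.
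\end{proof}

\section{Upper bounds for fixed $m$ and for a fixed field}\label{s7}

Let $K$ be a nonarchimedean local field, with valuation ring $\cO$, uniformizer $\varpi$, and residue field $\FF_q$ of characteristic $p$. Let $\chi$ be a character of $\cO/\varpi^m$ which is nontrivial on $\varpi^{m-1}\cO$; call it \emph{primitive}. It induces a character $\bar\chi$ of $\FF_q$. For $g\in\cO[x]$ put
$$
S_g(\chi):=\int_{\cO^n}\chi(g(x))|dx|,\qquad
S^0_g(\chi):=\int_{\ord\,g(x)\geq m-1}\chi(g(x))|dx|,
$$
the second integral being also over a subset of $\cO^n$. Then $S^0_g(\chi)$ is the mean of the $S_g(\chi')$ with $\bar\chi'=\bar\chi$.

Let $\cG(K)$ be the set of $g\in\cO[x]$ with leading form $f$. If $f$ is nonsingular, $d\geq3$ and $\sigma=n/d$, let $\cG'(K)$ be the subset of those without $d$-fold point. For large $p$, a $d$-fold point reduces to the only critical point of $g\bmod\varpi$. So its existence is unaffected by residue field extensions.

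\subsection{}\label{pas}
We use the following consequence of quantifier elimination and cell decomposition \cite{P}, \cite{CL}. There are polynomials $P_1,\ldots,P_J$ over $\ZZ$ in the coefficients of a polynomial $g$ of degree $\leq d$, with the following property. Put $\zeta=(\overline{\ac}\,P_j(g))_j$ and $\lambda=(m,(\ord\,P_j(g))_j)$, where $\overline{\ac}$ is the angular component, and both entries are $0$ if $P_j(g)=0$. Then, for large $p$ and all $\xi\in\FF_q$,
\begin{equation}\label{cell}
{\rm vol}\{x\in\cO^n\mid g(x)\equiv\xi\varpi^{m-1}\bmod\varpi^m\}=\sum_i n_i(\FF_q,\zeta,\xi)\,\varphi_i(\lambda,q).
\end{equation}
The sum is finite. The $n_i$ count the points of sets definable in the residue field. The $\varphi_i$ lie in the ring generated by the functions $h$ and $q^h$, with $h$ Presburger definable, and by the $(1-q^{-l})^{-1}$. All these data depend only on $n$ and $d$. In particular, $S^0_g(\chi)$ is determined by $\FF_q$, $\bar\chi$, $\zeta$ and $\lambda$.

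\subsection{}\label{frob}
Let $G$ be as in (\ref{G}), over any base, and let $e$ be adapted to $m$. Let $D^0$ and $D^1$ be the subschemes of $V_e$ where $G\equiv0$, resp.\ $G\equiv t^{m-1}$, modulo $t^m$. Scaling $y$ identifies $\{\ord\,G=m-1\}$ with $D^1\times\GG_m$. So the boundary map gives a map $\partial^i:H^i_c(D^0,\QQ_\ell)\to H^i_c(D^1,\QQ_\ell)$. Put
$$
\cK^i:=\ker\partial^i\oplus{\rm coker}\,\partial^{i-1}.
$$
Over $\CC$, the set $A_{e,m}$ is the union of $D^0$ and of $D^1$ times a closed half-plane with the origin removed. Hence $\dim\cK^i=\dim H^i_c(A_{e,m},\QQ)$, and
\begin{equation}\label{dimK}
\dim\cK^i\leq\dim H^{2\dim V_e-i}(e,m).
\end{equation}
Over $\FF_q$, the weights of $\cK^i$ are $\leq i$ by \cite{De}, and the alternating sum of the traces of Frobenius is $\#D^0(\FF_q)-\#D^1(\FF_q)$. Summing first over $y$ shows that this number is the sum of $\chi(G)$ over $V_e(\FF_q)$, for any primitive $\chi$ modulo $t^m$.

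\begin{lem}\label{fixm}
For each $m\geq1$ there are $c_m$, depending only on $n,d,m$, and $M_m$ such that
$$
|S^0_g(\chi)|\leq c_m\,q^{-\sigma m}
$$
for $K=\FF_q((t))$, $p>M_m$ and $g\in\cG(K)$. For $g\in\cG'(K)$ one gains a further factor $q^{-1/(4d)}$.
\end{lem}
\begin{proof}
We may assume that $g$ is a polynomial in $t$ of degree $<m+d$. Such $g$ are parametrized by an affine space over $\ZZ$. For each of them take $B_1=\AA^1$, and $e$ adapted to $m$ with entry $1$ on $B_1$. The $\cK^i$ form constructible sheaves on the parameter space over $\ZZ[1/\ell]$. By Corollary \ref{dbl} and (\ref{dimK}), they vanish at all complex points if $i>2\dim V_e-4\sigma m$. So they also vanish in large characteristic.

The substitutions $t\mapsto tu(t)$ are automorphisms of $\FF_q[t]/t^m$. Therefore the mean of $\chi(G)$ over $V_e(\FF_q)$ is the mean of $|S_g(\chi')|^2$ over all primitive $\chi'$. It follows that the mean of $|S^0_g|^2$ over the nontrivial $\bar\chi$ is $O(q^{-2\sigma m})$. This holds over all finite extensions of $\FF_q$ as well.

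It remains to pass from the mean to each $\bar\chi$. Let $F$ be the coefficient of $t^{m-1}$ in $g$, as a function on the scheme of $x\bmod t^m$ with $g(x)\equiv0\bmod t^{m-1}$. For large $p$, uniformly in $g$, the sheaves $R^iF_!\overline\QQ_\ell$ on $\AA^1$ are tame, and so their Fourier transforms are lisse on $\GG_m$ \cite[4.7, 4.8]{K1}. Thus $\bar\chi\mapsto S^0_g$ is the trace function of a virtual lisse sheaf on $\GG_m$. Write this as $\sum n_i\mathcal S_i$, with $n_i\neq0$ and the $\mathcal S_i$ irreducible and distinct. The $\mathcal S_i$ are pure \cite{De}, and $\sum|n_i|\,{\rm rk}\,\mathcal S_i$ is bounded by some $c_m$ depending only on $n,d,m$ \cite{K2}.

Let $\omega$ be the largest weight. By the orthogonality relations, $q^{-l\omega}$ times the mean square over $\FF_{q^l}$ has Ces\`aro limit $\sum n_i^2>0$ as $l\to\infty$, the sum being over the $\mathcal S_i$ of weight $\omega$. Hence $\omega\leq-2\sigma m$, which is the first claim.

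The $g$ without $d$-fold point form a constructible set. On it, Lemma \ref{strict} improves the mean square to $O(q^{-2\sigma m-1/(2d)})$, and the second claim follows in the same way.
\end{proof}

\begin{lem}\label{fixK}
There is $M$ such that for each $K$ with $p>M$ there is $c_K$ with
$$
|S^0_g(\chi)|\leq c_K\,q^{-\sigma m}m^{\kappa-1}
$$
for all $m\geq1$, all primitive $\chi$ and all $g\in\cG(K)$.
\end{lem}
\begin{proof}
Consider the affine space over $\QQ$ of all polynomials with leading form $f$. Take a log resolution of the product of those $P_j$ which do not vanish identically on it. Cover the resolution by finitely many affine charts $B_1$ with \'etale coordinates, in which these $P_j$ are units times monomials. Spread everything out over some $\ZZ[1/M!]$.

Since only $g\bmod\varpi^m$ matters, we may suppose that $g$ comes from an $\cO$-point of a chart with all coordinates nonzero. Let $e$ be adapted to $m$ and record their orders. By \ref{pas}, the sum $S^0_g(\chi)$ does not change when this point is moved while keeping its reduction and the orders and angular components of its coordinates. Take $G$ as in (\ref{G}) for the universal polynomial on the chart. By positivity,
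$$
|S^0_g(\chi)|^2\leq c'_K\,J_{e,m},\qquad J_{e,m}:=q^{\sum e_j}\int_{\{\ord\,a=e\}\subset X(\cO)}\chi(G).
$$

Integrating over $y$ expresses $(q-1)J_{e,m}$ through the volumes of the sets $\ord\,G\geq m$ and $\ord\,G\geq m-1$. Compute these on a log resolution of $G\prod a_j$ over $\QQ$, with good reduction for $p>M$. By the change of variables formula \cite{D}, the result is a combination of the numbers of $\FF_q$-points of the finitely many strata, with coefficients in $\ZZ[q^{\pm1}]$. By its motivic version \cite{DL}, the same combination of the classes of the strata equals
$$
(\LL-1)\,\LL^{-\dim V_e}\big([D^0]-[D^1]\big).
$$

Take $\ell$-adic realizations. After cancellation, this virtual Galois representation involves only Tate twists of the irreducible constituents of the cohomology of the strata. These constituents are finite in number. For $p>M$, with $M$ independent of $e$ and $m$, each is unramified and pure of a weight independent of $p$. On the other hand, $[D^0]-[D^1]$ realizes to $\sum(-1)^i\cK^i$, and $\cK^i$ has weights $\leq i$. So (\ref{dimK}) and Corollary \ref{dbl} give
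$$
(q-1)J_{e,m}\leq(q+1)\sum_j\dim H^j(e,m)\,q^{-j/2}\leq c''_K\,q^{-2\sigma m}m^{2\kappa-2}.\qedhere
$$
\end{proof}

\section{Proofs of the main theorems}\label{s8}

The last two lemmas are combined by means of the following one.

\begin{lem}\label{rec}
Let $\mathcal B\subset\QQ^r$ be finite, let $R\geq1$, and let $m:\NN^r\to\ZZ_{>0}$ be affine. There are a finite set $\Lambda\subset\NN^r$ and $c>0$ with the following property. Let $q\geq2$ and $\Theta(\lambda)=\sum_{\beta\in\mathcal B}Q_\beta(\lambda)q^{\beta\cdot\lambda}$, with complex polynomials $Q_\beta$ of degree $<R$. If $\Theta/m^{\kappa-1}$ is bounded on $\NN^r$, then $|\Theta|\leq c\,m^{\kappa-1}\max_\Lambda|\Theta|$.
\end{lem}
\begin{proof}
We use induction on $r$. Let $\tau_j$ be the shift in $\lambda_j$. For $\beta\in\mathcal B$, take the product of the operators $(\tau_j-q^{\beta'_j})^R$ over all $j$ and all $\beta'\in\mathcal B$ with $\beta'_j\neq\beta_j$. It kills the terms with exponent other than $\beta$, and is invertible on those with exponent $\beta$. So $Q_\beta q^{\beta\cdot\lambda}$ is a linear combination of shifts of $\Theta$, and is $O(m^{\kappa-1})$.

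We may therefore assume that all $\beta_j\leq0$. Moreover, as a polynomial in the $\lambda_j$ with $\beta_j=0$, the polynomial $Q_\beta$ has degree $<\kappa$ and involves only variables on which $m$ depends. Hence each monomial $\lambda^\alpha$ occurring in $Q_\beta$ satisfies $\lambda^\alpha q^{\beta\cdot\lambda/2}\leq c'm^{\kappa-1}$, with $c'$ independent of $q$.

Suppose that $|\Theta|\leq1$ on a large fixed box. The same operators bound the coefficients of $Q_\beta$ by $c'q^{c'}$. For $\beta=0$ they bound them by $c'$, since the operator and its inverse are then bounded uniformly in $q$. This proves the claim when all $\lambda_j$ exceed some fixed number. The rest of $\NN^r$ is covered by finitely many sets on which one $\lambda_j$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
By quantifier elimination, for large $p$ the image of $\cG(K)\times\ZZ_{>0}$ under $(g,m)\mapsto(\zeta,\lambda)$ depends only on the residue field. It is a finite union of products of a definable subset of $\FF_q^J$ and a Presburger set. Treating the coefficients of $f$ as parameters shows that these Presburger sets belong to a finite list depending only on $n$ and $d$, because a nonzero integer has order $0$ for large $p$. By \cite{C3}, each is a finite union of images of affine maps from some $\NN^r$, on which the Presburger functions in (\ref{cell}) become affine.

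Fix such a piece, and fix $K$, $\bar\chi$ and $\zeta$. By (\ref{cell}), the function $\Theta=q^{\sigma m}S^0_g(\chi)$ has the shape required in Lemma \ref{rec}, with data depending only on $n,d,\sigma$. By Lemma \ref{fixK}, $\Theta/m^{\kappa-1}$ is bounded. The values of $\Theta$ on $\Lambda$ involve finitely many $m$, and they are also attained over $\FF_q((t))$. So Lemma \ref{fixm} bounds them for large $p$. We obtain
\begin{equation}\label{S0}
|S^0_g(\chi)|\leq c\,q^{-\sigma m}m^{\kappa-1},
\end{equation}
with $c$ depending only on $n,d,\sigma$.

Finally, $S_g(\chi)=\sum_h\chi(h)S^0_{g-h}(\chi)$, where $h$ runs through representatives of $\cO/\varpi^{m-1}$. Consider those polynomials $h'\mapsto P_j(g-h')$ which are not identically zero. Suppose that none has a root $h'\in\overline K$ with $\ord(h'-h)\geq m-1$. Then their orders and angular components are constant on $h+\varpi^{m-1}\cO$. By (\ref{cell}), so is the volume of $\{g\equiv h'\bmod\varpi^m\}$, and thus $S^0_{g-h}(\chi)=0$. Hence at most $\sum\deg P_j$ terms are nonzero, and (\ref{S0}) gives the theorem.
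\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Take the toric modification given by a projective regular subdivision of the normal fan of $\Delta_0(f)$. By nondegeneracy, the strict transform $E_*$ of $\{f=0\}\cap(\CC^\times)^n$ is smooth and transversal to the toric boundary. The ray with primitive vector $k$ has $\nu=\sum k_j$ and $N=\min_{i\in\Delta_0(f)}k\cdot i$. One has $\nu\geq\sigma N$, with equality exactly on a cone of dimension $\kappa$. So this is a resolution of type $(\sigma,\kappa)$, and Theorem \ref{B} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Hu}]
By the Chinese remainder theorem, it suffices to show that $|S_g(\chi)|\leq q^{-m(n-s)/d}$ for large $p$. By Bertini's theorem, after a linear change of variables over $\QQ$ the form $f(x_1,\ldots,x_{n-s},0,\ldots,0)$ is nonsingular. Fixing the last $s$ variables gives polynomials with this leading form. So we may assume that $s=0$, and we put $\sigma=n/d$.

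For $d=2$, complete the square. Let $d\geq3$. If $g\in\cG'(K)$, repeat the proof of Theorem \ref{B} with the definable class $\cG'$ and with $\Theta=q^{\sigma m+1/(4d)}S^0_g(\chi)$. This gives $|S_g(\chi)|\leq c\,q^{-1/(4d)}q^{-\sigma m}$, which suffices for large $p$. If $m=1$, Deligne's bound $(d-1)^nq^{-n/2}$ suffices.

In the remaining case, $m\geq2$ and $g(x_0+\varpi x)=g(x_0)+\varpi^dg_1(x)$ with $g_1\in\cG(K)$. The only critical point of $g\bmod\varpi$ is the class of $x_0$, so only this class contributes to the integral. For $m\leq d$ we get $|S_g(\chi)|=q^{-n}\leq q^{-\sigma m}$. For $m>d$ we get $|S_g(\chi)|=q^{-n}|S_{g_1}(\chi_1)|$, with $\chi_1$ primitive modulo $\varpi^{m-d}$. Induction on $m$ finishes the proof.
\end{proof}

\section{Comparison with earlier approaches}

In \cite{DS} and \cite{C} the sum is split along a toric resolution, and each piece is bounded separately. For the family of all $g$ we have no control on the numerical data of a resolution. Instead, Proposition \ref{fg} shows that a divisor matters asymptotically only through its cycle class, and Proposition \ref{smith} carries the extremal classes back to $f$. Part (ii) of the latter is what preserves the power of $m$.

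Several tools are adapted from elsewhere. The filtration of section \ref{s3} is that of \cite{BFLN}. Products defined by colliding points are familiar from affine Grassmannians; for products on contact loci see also \cite{B}. The use of $z^\ell-\epsilon$ with Steenrod powers is modelled on Lonergan \cite{L} and on Seidel's equivariant pair-of-pants product \cite{S}. The proof of Proposition \ref{fg} follows Evens' argument in group cohomology \cite{E}. Interpolation is used for uniformity in $p$ by Nguyen \cite{N2}. For real oscillatory integrals in two variables, stability of both the exponent and the logarithmic power is Karpushkin's theorem \cite{Ka}.

\medskip\noindent\textbf{Examples.}
\begin{itemize}
\item[(1)] The polynomials $g=(x^2-p^ly)^2+y^4$ are degenerate and vary with $p$. Their leading form is $x^4+y^4$. So $|S_g(p^m)|\leq p^{-m/2}$ for all $l$ and $m$, once $p$ is large.
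\item[(2)] Let $g$ be $x_1^3+\cdots+x_n^3$ plus any polynomial of degree at most $2$. The exponent in \cite{N1} is $n/4$. Theorem \ref{Hu} gives the optimal bound $N^{-n/3}$.
\end{itemize}

\section{Other local fields}

Sections \ref{s7} and \ref{s8} were written for an arbitrary nonarchimedean local field. They therefore prove the following.

\begin{theorem}
Let $f$ have a resolution of type $(\sigma,\kappa)$. There are $c$, depending only on $n,d,\sigma$, and $M$, depending only on $f$, such that
$$
|S_g(\chi)|\leq\min\big(c\,q^{-\sigma m}m^{\kappa-1},\ q^{-m(n-s)/d}\big)
$$
for every nonarchimedean local field $K$ of residue characteristic $>M$, every $g\in\cO[x]$ with leading form $f$, every $m>0$ and every primitive character $\chi$ of $\cO/\varpi^m$.
\end{theorem}

\end{document}
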